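\documentclass[10pt]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\title{Poincar\'e--Einstein metrics with measurable conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the asymptotic Dirichlet problem for the Einstein equation with boundary data that are small only in the supremum norm.
As a consequence, the conformal infinities of nondegenerate Poincar\'e--Einstein metrics form an open set in the $C^0$ topology.
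The data may be merely measurable, and every Einstein metric uniformly close to a nondegenerate Poincar\'e--Einstein metric is obtained from such data.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\overline{X}=X\sqcup M$ be a compact connected manifold of dimension $n+1\ge4$ with boundary $M$, and let $x$ be a boundary defining function.
A metric $g$ on $X$ is \emph{Poincar\'e--Einstein} if $\Ric_g=-ng$ and $x^2g$ extends to a $C^2$ metric on $\overline{X}$ whose restriction to $TM$ is conformal to a smooth metric $h$.
The class $[h]$ is the \emph{conformal infinity} of $g$.
We call $g$ \emph{nondegenerate} if $\Delta_L+2n$ has no $L^2$ kernel, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric 2-tensors.
This holds for hyperbolic space, and more generally if the sectional curvature is negative~\cite{Biquard,Lee}.

In this article, we show that the solvability of the Dirichlet problem for such metrics is stable under $C^0$ perturbations of the conformal infinity, and we classify the bounded Einstein deformations that result.
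This extends the theorem of Graham--Lee~\cite{GL} to a class of data that is invariant under scaling.

Fefferman and Graham~\cite{FG} solved the Dirichlet problem formally for every conformal class.
The formal solution suffices for the construction of invariants, such as the $Q$-curvature of Weyl structures of Hirachi--L\"ubbe--Matsumoto~\cite{HLM}.
The basic open question behind this correspondence is which classes bound a true solution.
A solution exists on a collar~\cite{GS}, but there are classes on $S^7$ with no solution on the ball~\cite{GH}.
Graham and Lee found solutions for small perturbations of the round sphere, and Biquard~\cite{Biquard} and Lee~\cite{Lee} extended this to perturbations of any nondegenerate solution.
These theorems require at least two derivatives of the perturbation to be small.
Bahuaud--Lee~\cite{BL} treated data of class $C^{1,1}$; for moduli spaces, compactness and uniqueness, see~\cite{Anderson08,CGQ}.
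We know of no earlier existence theorem in which only the size of the perturbation is restricted.

Fix a nondegenerate Poincar\'e--Einstein metric $g_0$ with conformal infinity $[h_0]$.
We write $\Lambda^l$ for the space of tensors on $X$ whose $C^{l,1/2}$ norms on the unit balls of $g_0$ are uniformly bounded.

\begin{thm}
\label{thm:smooth}
There are constants $\varepsilon>0$ and $C$ with the following property.
If $h$ is a smooth metric on $M$ with $\sup_M\abs{h-h_0}_{h_0}<\varepsilon$, then $[h]$ is the conformal infinity of a nondegenerate Poincar\'e--Einstein metric $g$ on $X$, and
\begin{equation*}
\norm{g-g_0}_{\Lambda^2}\le C\sup_M\abs{h-h_0}_{h_0}.
\end{equation*}
\end{thm}

Thus the conformal infinities of nondegenerate Poincar\'e--Einstein metrics on $X$ form a $C^0$-open set.
The curvature of $h$ is unrestricted, and yet it has no effect on the estimate for $g$.
Smallness in $C^0$ is still assumed; we do not settle the existence problem for arbitrary classes.

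Since no derivative of $h$ is involved, it is natural to allow measurable data.
Let $E_0$ be the bundle of $h_0$-trace-free symmetric 2-tensors on $M$.
A measurable conformal structure close to $[h_0]$ has a unique representative $h_0+a$ with $a\in L^\infty(M;E_0)$.
Let $x$ be the geodesic defining function of $g_0$ associated to $h_0$, so that points near $M$ are written as $(x,y)$.
A limit at $y_0\in M$ is \emph{nontangential} if it holds in every cone $d(y,y_0)\le Ax$.
To remove the action of diffeomorphisms, we use the Bianchi gauge
\begin{equation}
\label{eq:gauge}
B_{g_0}g:=\delta_{g_0}g+\tfrac12\,d\tr_{g_0}g=0.
\end{equation}

\begin{thm}
\label{thm:measurable}
There are $\varepsilon>0$ and a real-analytic map $a\mapsto g[a]$ from the ball $\norm{a}_\infty<\varepsilon$ of $L^\infty(M;E_0)$ to $g_0+\Lambda^2$ such that the following hold.
\begin{enumerate}
\item $g[a]$ is a smooth complete metric satisfying $\Ric=-ng[a]$ and \eqref{eq:gauge}. For every $l$, we have $\norm{g[a]-g_0}_{\Lambda^l}\le C_l\norm{a}_\infty$.
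\item At almost every $y\in M$, the tensor $x^2g[a]$ tends nontangentially to $dx^2+h_0+a(y)$, and the sectional curvatures of $g[a]$ tend nontangentially to $-1$.
\item If $a$ is smooth on an open set $U\subset M$, then $x^2g[a]$ has a $C^2$ extension to $X\cup U$.
\end{enumerate}
\end{thm}

The converse is a nonlinear Fatou theorem, in which nothing is assumed about convergence at infinity.
It shows that $L^\infty$ is exactly the space of boundary values of bounded Einstein deformations.

\begin{thm}
\label{thm:converse}
There is $\varepsilon'>0$ such that the following hold for smooth metrics $g$ on $X$ with $\Ric_g=-ng$.
\begin{enumerate}
\item If $\norm{g-g_0}_{\Lambda^2}<\varepsilon'$ and $g$ satisfies \eqref{eq:gauge}, then $g=g[a]$ for exactly one $a$.
\item If $\sup_X\abs{g-g_0}_{g_0}<\varepsilon'$, then $g=\varphi^*g[a]$ for some $a$ and some diffeomorphism $\varphi$. The map $\varphi$ moves points a bounded distance and commutes with all common isometries of $g$ and $g_0$.
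\end{enumerate}
\end{thm}

For hyperbolic space, these results are a small-data counterpart of the measurable Riemann mapping theorem of Ahlfors--Bers~\cite{AB}, with Einstein metrics in place of hyperbolic ones.
As in that theory, they pass to arbitrary quotients.

\begin{cor}
\label{cor:Kleinian}
There is $\varepsilon_n>0$, depending only on $n$, such that the following hold for every complete hyperbolic manifold $\mathbb{H}^{n+1}/\Gamma$.
\begin{enumerate}
\item If $[h_0+a]$ is a $\Gamma$-invariant measurable conformal structure on $S^n$ with $\norm{a}_\infty<\varepsilon_n$, then $g[a]$ descends to $\mathbb{H}^{n+1}/\Gamma$.
\item Every metric on $\mathbb{H}^{n+1}/\Gamma$ that satisfies $\Ric_g=-ng$ and is within $\varepsilon_n$ of the hyperbolic metric in $C^0$ is isometric to $g[a]$ for a $\Gamma$-invariant structure $[h_0+a]$.
\item If the conical limit set of $\Gamma$ has positive measure, then every metric as in (2) has constant curvature.
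\end{enumerate}
\end{cor}

In particular, any smooth conformal class on the conformal boundary of $\mathbb{H}^{n+1}/\Gamma$ with $\norm{a}_\infty<\varepsilon_n$ is realized: extend $a$ by zero to the limit set.
The group may have cusps and need not be finitely generated.
Certain geometrically finite quotients were treated by Bahuaud--Rochon~\cite{BR}.
Part (3) is in the spirit of Sullivan's rigidity theorem~\cite{Sullivan}.

We also return to Weyl structures.
For $n$ even, the $Q$-curvature of a Weyl structure $\nabla=\nabla^h+\beta$ integrates to an invariant of $([h],\nabla)$~\cite{HLM}.
For $n=6$, the formula for the Branson--Gover operator $L_1$ in~\cite{AG,HLM} shows that this invariant is
\begin{equation}
\label{eq:Weyl}
\int_MQ_h\,dV_h+4\int_M\Bigl\langle\bigl(\Delta_h-\Ric+\tfrac25\Scal\bigr)d\beta,d\beta\Bigr\rangle dV_h.
\end{equation}
It is shown in~\cite{HLM} that the invariant is minimized by the Levi-Civita connections if $[h]$ contains an Einstein metric of positive scalar curvature, and the question of the spectrum of $L_1$ is raised there.
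One might expect an Einstein filling with nearly constant curvature to have the same effect.
It does not.

\begin{cor}
\label{cor:examples}
For any $N\ge1$, the $(n+1)$-ball carries a Poincar\'e--Einstein metric with sectional curvatures within $1/N$ of $-1$ whose conformal infinity has Yamabe constant less than $-N$.
If $n=6$, we may also arrange that \eqref{eq:Weyl} has Morse index at least $N$ at the Levi-Civita connections.
\end{cor}

The difficulty in our theorems is that $0$ is an indicial root of $\Delta_L+2n$, so this operator is not Fredholm on bounded tensors.
We measure derivatives by Carleson norms instead.
This idea comes from the work of Koch--Tataru~\cite{KT} on the Navier--Stokes equations and of Koch--Lamm~\cite{KL} on the Ricci flow with rough data.
The norms are variants of the tent space norms of~\cite{CMS}, and our integrations by parts are related to those of Kenig--Pipher~\cite{KP}.
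The gauge \eqref{eq:gauge} is Biquard's.
Two further observations make the method work here.
First, a tangential derivative in a source term can be traded for a power of $x$, which moves the problem into the Fredholm range.
Second, the Einstein operator has an exact family of constant solutions, and this allows us to cancel all the nonlinear terms that would accumulate over many scales.
Section~\ref{sec:prelim} collects the known results we use and introduces the norms.
The linear problem is solved in Section~\ref{sec:linear}, and the theorems are proved in Section~\ref{sec:proof}.
Section~\ref{sec:hyperbolic} contains the proofs of the corollaries.

\section{Preliminaries: the linearized operator and Carleson norms}
\label{sec:prelim}

We put $L=\Delta_L+2n$, computed with $g_0$.
Unless otherwise stated, constants depend only on $g_0$, $h_0$ and orders of differentiability.

\begin{prop}[Chru\'sciel--Delay--Lee--Skinner~\cite{CDLS}, Fefferman--Graham~\cite{FG}]
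\label{prop:collar}
There is a collar of $M$ in which
\begin{equation*}
g_0=\frac{dx^2+h_x}{x^2},\qquad h_x=h_0+x^2h_2+O(x^{5/2}),
\end{equation*}
where $h_2$ is smooth. The estimate of the remainder persists under any number of applications of $x\partial_x$ and of derivatives along $M$.
\end{prop}

We use this collar to define the smooth structure near $M$.
After multiplying $h_0$ by a constant, we may assume that the collar contains $(0,10]\times M$ and that the injectivity radius of $h_0$ exceeds $10$.
We extend $x$ to $X$ so that $x>10$ elsewhere, and set $\Lambda^l_s=x^s\Lambda^l$.
The metric $g_0$ has bounded geometry, so interior estimates hold uniformly on its unit balls.

\begin{prop}[Lee~{\cite[Theorem C and Proposition D]{Lee}}]
\label{prop:Lee}
The operator $L$ is an isomorphism $H^2\to L^2$, and an isomorphism $\Lambda^{l+2}_s\to\Lambda^l_s$ for $0<s<n$ and $l\ge0$.
Its essential spectrum in $L^2$ is $[n^2/4,\infty)$.
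\end{prop}

The case $l>0$ follows from the case $l=0$ by interior estimates.
By the usual characterization of the bottom of the essential spectrum, there is $x_1\in(0,1)$ such that
\begin{equation}
\label{eq:gap}
\langle Lv,v\rangle_{L^2}\ge\bigl(\tfrac n2-\tfrac14\bigr)^2\norm{v}_{L^2}^2
\qquad\text{if $v$ has compact support in $\{x<x_1\}$}.
\end{equation}

On the collar, we identify a symmetric 2-tensor $u$ with $x^2u$, regarded as an $x$-dependent section of the bundle $E=S^2(\mathbb{R}\,dx\oplus T^*M)$ over $M$.
The norms defined by $g_0$ and by $dx^2+h_0$ then agree up to a factor $1+O(x)$.
We say that $u$ has \emph{boundary value} $a$ if this section tends to $a$ nontangentially almost everywhere.
We have $E=E_0\oplus E_1\oplus E_2$, where $E_1$ consists of the mixed tensors and $E_2$ is spanned by $dx^2$ and $h_0$.
Write $u=u^\top+u^\perp$ with $u^\top\in E_0$ and $u^\perp\in E_1\oplus E_2$.

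Let $\nabla$ be the Levi-Civita connection of $h_0$ and $\Delta=\nabla^*\nabla$; both preserve this splitting.
Choose finitely many vector fields $Y_j$, $j\ge1$, on $M$ with $\sum Y_j\otimes Y_j=h_0^{-1}$, and put
\begin{equation*}
\nabla_j=\nabla_{Y_j},\qquad D_0=x\partial_x,\qquad D_j=x\nabla_j.
\end{equation*}
The index $j$ is always positive, while $i$ and $i'$ may also be $0$.
We shall often use the identity
\begin{equation}
\label{eq:commutator}
D_j=D_0D_j-D_jD_0.
\end{equation}
An operator is called \emph{admissible} if it is a polynomial in the $D_i$ whose coefficients stay bounded under repeated application of $D_0$ and the $\nabla_j$.
If $R$ is admissible, then so is $[\nabla_j,R]$, and its order is at most that of $R$.
By Proposition~\ref{prop:collar},
\begin{equation}
\label{eq:L}
L=I(D_0)+\sum_jD_jR_j+xR.
\end{equation}
Here $R$ is admissible of order two, and the $R_j$ are admissible of order one with coefficients independent of $x$.
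The indicial operator is known from~\cite{GL,Lee}:
\begin{equation}
\label{eq:indicial}
I(s)=(n+\kappa-s)(s+\kappa),\qquad
\kappa=0,\ 1,\ \tfrac12\bigl(\sqrt{n^2+8n}-n\bigr)\quad\text{on $E_0$, $E_1$, $E_2$}.
\end{equation}
In particular, $I(0)$ equals $0$, $n+1$ and $2n$ on the three summands.

We next define the Carleson norms.
For $p=(x,y)$ with $x\le1$, let $\abs{f}_l(p)$ be the $C^{l,1/2}$ norm of $f$, with respect to $g_0$, on the box $W(p)=[x/2,2x]\times B(y,x)$.
Put $T(y,r)=(0,r]\times B(y,r)$ and $d\mu=dx\,dV_{h_0}/x$; this measure is comparable to $x^ndV_{g_0}$.
For $q=1,2$, let $T^q_l$ be the Banach space with norm
\begin{equation*}
\norm{f}_{T^q_l}=\norm{f}_{\Lambda^l}+\sup_{y\in M,\ 0<r\le1}\Bigl(r^{-n}\int_{T(y,r)}\abs{f}_l^q\,d\mu\Bigr)^{1/q}.
\end{equation*}
We have the continuous inclusions and products
\begin{equation}
\label{eq:products}
\Lambda^l_s\subset T^1_l\subset T^2_l\quad(s>0),\qquad
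\Lambda^l\cdot T^q_l\subset T^q_l,\qquad
T^2_l\cdot T^2_l\subset T^1_l.
\end{equation}
If $f$ is supported in a layer $\delta/2\le x\le\delta$, then $\norm{f}_{T^q_l}\le C\norm{f}_{\Lambda^l}$ uniformly in $\delta$.

Fubini's theorem gives three more properties.
Enlarging the boxes $W(p)$ by a fixed factor gives an equivalent norm.
A bound $\int_{T(y,r)}\abs{f}^2d\mu\le Cr^n$ implies the same bound for the quadratic means of $f$ over such boxes; this is how interior estimates will be applied.
Finally, if $f\in T^2_l$, then the integral of $\abs{f}_l^2\,dV_{g_0}$ over any cone with vertex $y$ is finite for almost every $y$.
Hence
\begin{equation}
\label{eq:zero}
\abs{f}_l\to0\quad\text{nontangentially almost everywhere, for $f\in T^2_l$}.
\end{equation}

\section{Linear Dirichlet problem with bounded data}
\label{sec:linear}

Fix $k=10$ and a cutoff function $\zeta(x)$ that equals $1$ for $x\le1/2$ and $0$ for $x\ge1$.
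Let $\cX$ be the Banach space of symmetric 2-tensors $u$ such that
\begin{equation*}
u\in\Lambda^{k+2},\qquad\zeta D_iu\in T^2_{k+1},\qquad\zeta u^\perp\in T^2_{k+2}.
\end{equation*}
Let $\cY\subset T^2_k$ be the space of sums
\begin{equation*}
f=f_0+\sum_iD_i(\zeta F_i),\qquad f_0\in T^1_k,\quad F_i\in T^2_{k+1},
\end{equation*}
with the quotient norm.
Our goal in this section is the following.

\begin{prop}
\label{prop:linear}
For $a\in L^\infty(M;E_0)$ and $f\in\cY$, the equation $Lu=f$ has a unique bounded solution with boundary value $a$. It satisfies
\begin{equation*}
\norm{u}_\cX\le C(\norm{a}_\infty+\norm{f}_\cY).
\end{equation*}
Moreover, every bounded solution of $Lu=0$ has a boundary value in $L^\infty(M;E_0)$.
\end{prop}

We write the solution as $u=Pa+Gf$.
All the constructions below are linear and bounded in the norms indicated.
We begin with sources that are tangential derivatives.

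\begin{lem}
\label{lem:tangential}
Let $l\ge1$, $F\in T^2_l$ and $f\in\Lambda^{l-1}_1$. Then there is $v\in T^2_{l+1}$ with $Lv=D_j(\zeta F)+f$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:Lee}, there is $w\in\Lambda^{l+2}_1$ with $Lw=x\zeta F$.
We claim that $w/x\in T^2_{l+2}$.

Let $2\delta<r<x_1/4$.
Take a cutoff function $\chi$ that equals $1$ on $T(y,r)\cap\{x\ge2\delta\}$ and is supported in $T(y,2r)\cap\{x\ge\delta\}$.
We may choose it so that $\abs{d\chi}_{g_0}$ is $O(1)$ in the top and bottom layers and $O(x/r)$ elsewhere.
Then $\int\abs{d\chi}^2d\mu\le Cr^n$, uniformly in $\delta$.
For $\phi=\chi x^{n/2-1}$, we have
\begin{equation*}
\langle Lw,\phi^2w\rangle_{L^2}=\langle L(\phi w),\phi w\rangle_{L^2}-\int\abs{d\phi}^2\abs{w}^2dV_{g_0}.
\end{equation*}
Since $\abs{d\log x}=1$, we also have $\abs{d\phi}^2\le(n/2-1/2)^2\phi^2+Cx^{n-2}\abs{d\chi}^2$.
Thus \eqref{eq:gap} and the Cauchy--Schwarz inequality give
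\begin{equation*}
\int\chi^2\abs{w/x}^2d\mu\le C\int\chi^2\abs{F}^2d\mu+C\sup\abs{w/x}^2\int\abs{d\chi}^2d\mu\le Cr^n\norm{F}_{T^2_l}^2.
\end{equation*}
Let $\delta\to0$.
A set $T(y,r)$ with larger $r$ is covered by boundedly many small ones and a fixed compact set.
The claim now follows from interior estimates.

Consequently $v_1=\zeta\nabla_jw=\zeta D_j(w/x)$ lies in $T^2_{l+1}$, and
\begin{equation*}
Lv_1=\zeta D_j(\zeta F)+[L,\zeta\nabla_j]w.
\end{equation*}
The commutator is admissible of order two, so the last term lies in $\Lambda^l_1$.
Hence $D_j(\zeta F)+f-Lv_1\in\Lambda^{l-1}_1$.
Another application of Proposition~\ref{prop:Lee} removes this error by a correction in $\Lambda^{l+1}_1\subset T^2_{l+1}$.
\end{proof}

By \eqref{eq:L}, it remains to invert the indicial operator modulo tangential derivatives.
We treat the two factors in \eqref{eq:indicial} separately.
For $s>0$ and $f$ supported in $\{x\le1\}$, put
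\begin{equation*}
S_sf(x,y)=\int_1^\infty t^{-s}f(tx,y)\,\frac{dt}{t},\qquad\text{so that}\qquad(s-D_0)S_sf=f.
\end{equation*}
The map $(x,y)\mapsto(tx,y)$ sends $W(x,y)$ into $W(tx,y)$, and its derivatives are uniformly bounded for $t\ge1$.
The part of $(0,tr]\times B(y,r)$ with $x>r$ has $\mu$-measure at most $Cr^n\log t$.
Therefore $f(tx,y)$ has $T^q_l$ norm at most $C(1+\log t)\norm{f}_{T^q_l}$, and $S_s$ is bounded on $T^q_l$.

The other factor is replaced by a heat operator.
For $f$ supported in $\{x\le1\}$, the equation
\begin{equation}
\label{eq:heat}
(D_0+\kappa+x^2\Delta)w=f
\end{equation}
is solved on the collar by
\begin{equation}
\label{eq:Duhamel}
w(x)=e^{-x^2\Delta/2}a+\int_0^x(t/x)^\kappa e^{-(x^2-t^2)\Delta/2}f(t)\,\frac{dt}{t},
\end{equation}
where we take $a=0$ if $\kappa>0$.

\begin{lem}
\label{lem:heat}
Let $l\ge2$ and let $w$ be given by \eqref{eq:Duhamel}.
\begin{enumerate}
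\item If $\kappa>0$ and $f\in T^2_l$, then $\zeta w\in T^2_l$.
\item If $\kappa=0$, $f\in T^1_l$ and $a\in L^\infty$, then $\zeta w\in\Lambda^l$ and $\zeta D_iw\in T^2_{l-2}$. The boundary value of $w$ is $a$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $e^{-\tau\Delta}$ is dominated by the scalar heat kernel, hence by $C\tau^{-n/2}e^{-d^2/C\tau}$ for bounded $\tau$.
In case (1), it follows at once that $w$ is bounded.
In case (2), the first term of \eqref{eq:Duhamel} is bounded by $\norm{a}_\infty$, and the part $t>x/2$ of the integral by $\sup\abs{f}$.
The remaining part is at most
\begin{equation}
\label{eq:Gaussian}
Cx^{-n}\int_{t\le x/2}e^{-d(y,y')^2/Cx^2}\abs{f(t,y')}\,d\mu(t,y').
\end{equation}
Covering $M$ by balls of radius $x$, we see that this is at most $C\norm{f}_{T^1_l}$.

Let $\chi$ be a cutoff function on $M$ for $B(y,r)\subset B(y,2r)$, with $\abs{\nabla\chi}\le C/r$.
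Pair \eqref{eq:heat} with $\chi^2w$ and integrate over $\delta\le x\le r$ against $d\mu$.
The term with $D_0$ gives only boundary terms, and we obtain
\begin{equation*}
\int\chi^2\bigl(\kappa\abs{w}^2+\tfrac12\abs{x\nabla w}^2\bigr)d\mu\le Cr^n\sup\abs{w}^2+\int\chi^2\abs{f}\abs{w}\,d\mu.
\end{equation*}
In case (1), the Cauchy--Schwarz inequality and the limit $\delta\to0$ give $\int_{T(y,r)}\abs{w}^2d\mu\le Cr^n$.
In case (2), we bound $w$ by its supremum in the last integral and get $\int_{T(y,r)}\abs{x\nabla w}^2d\mu\le Cr^n$.

On a rescaled box $W(p)$, equation \eqref{eq:heat} is uniformly parabolic with smooth coefficients.
Interior estimates give (1), and also $\zeta w\in\Lambda^l$ in case (2).
In that case, $\nabla w$ solves a heat equation with source $\nabla f+O(x^2)(w,\nabla w)$, so the same estimates give $\zeta D_jw\in T^2_{l-1}$.
Then \eqref{eq:heat} gives $\zeta D_0w\in T^2_{l-2}$.

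It remains to find the boundary value in case (2).
The first term of \eqref{eq:Duhamel} tends to $a$ nontangentially almost everywhere, by the Fatou theorem for the heat equation.
Since $f$ is bounded, the part $t>x/2$ of the integral tends to zero at every point where \eqref{eq:zero} holds.
Finally, put $\nu_\delta(y)=\int_0^\delta\abs{f(t,y)}\,dt/t$.
For $x<\delta$ in a cone with vertex $y_0$, the expression \eqref{eq:Gaussian} is bounded by a constant times the Hardy--Littlewood maximal function of $\nu_\delta$ at $y_0$.
As $\nu_\delta$ decreases to zero in $L^1(M)$, the weak type inequality shows that \eqref{eq:Gaussian} tends to zero for almost every $y_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
We first prove existence.
Call a tensor \emph{solvable} if it equals $Lv$ for some $v\in T^2_2$.
Such a $v$ has boundary value zero by \eqref{eq:zero}.
The sources in Lemma~\ref{lem:tangential} are solvable.
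They include those of compact support, so we may assume that all sources are supported in $\{x\le1\}$.

Let $f\in T^2_l$, $l\ge3$, take values in $E_1$ or $E_2$, and let $\kappa>0$ be the corresponding number in \eqref{eq:indicial}.
Solve \eqref{eq:heat} with right-hand side $S_{n+\kappa}f$.
Then $\zeta w\in T^2_l$ and
\begin{equation}
\label{eq:parametrix}
I(D_0)w=f-(n+\kappa-D_0)x^2\Delta w.
\end{equation}
We have $x^2\Delta=-\sum D_jD_j+xR'$ with $R'$ admissible of order one, and $D_0D_j=D_j(D_0+1)$.
By \eqref{eq:L}, the difference $L(\zeta w)-f$ is therefore a sum of terms $D_j(\zeta F)$ with $F\in T^2_{l-2}$ and of a term in $\Lambda^{l-2}_1$.
Hence $f$ is solvable.

Next, $D_0(\zeta F)$ is solvable for $F\in T^2_l$, $l\ge4$.
Its components in $E_1$ and $E_2$ have just been treated.
For the component in $E_0$, take $w=S_n(\zeta F^\top)\in T^2_l$.
Then $I(D_0)w=D_0(\zeta F^\top)$, and $Lw-I(D_0)w$ is solvable by \eqref{eq:L} and Lemma~\ref{lem:tangential}.

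We are left with the datum $a$ and a source $f\in T^1_k$ with values in $E_0$.
Let $w$ be given by Lemma~\ref{lem:heat}(2) for $a$ and $S_nf$.
It takes values in $E_0$ and satisfies \eqref{eq:parametrix} with $\kappa=0$.
Now $w$ need not lie in $T^2_0$, but $\zeta D_iw\in T^2_{k-2}$.
In $L(\zeta w)-f$, the only terms not already of the form treated above come from the terms $c$ of order zero in the $R_j$.
For them, \eqref{eq:commutator} gives
\begin{equation*}
D_j(cw)=D_0\bigl(D_j(cw)\bigr)-D_j(cD_0w).
\end{equation*}
Thus $L(\zeta w)-f$ is a sum of terms $D_i(\zeta F)$ with $F\in T^2_{k-3}$ and of a term in $\Lambda^{k-3}_1$, and so it is solvable.

For general $f\in\cY$, we have now found a bounded solution $u$ with boundary value $a$ such that $\zeta D_iu$ and $\zeta u^\perp$ lie in $T^2_0$.
We recover the missing derivatives by interior estimates.
They first give $u\in\Lambda^{k+2}$.
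For $p=(x_0,y_0)$, extend $u^\top(p)$ by radial parallel transport from $y_0$ to a section $c$ of $E_0$ independent of $x$.
On a slightly enlarged box $W'\supset W(p)$, the tensors $D_ic$ and $Lc$ are $O(x_0\sup\abs{u})$ together with their derivatives.
Schauder's estimate for $u-c$ gives
\begin{equation*}
\abs{u-c}_{k+2}(p)\le C\Bigl(\sup_{W'}\bigl(\textstyle\sum_i\abs{D_iu}+\abs{u^\perp}\bigr)+\norm{f}_{C^{k,1/2}(W')}+x_0\sup\abs{u}\Bigr).
\end{equation*}
Since $\cY\subset T^2_k$, we conclude that $u\in\cX$, with the asserted bound.

We turn to the homogeneous equation.
Let $\psi$ be a smooth tensor of compact support and $\phi=L^{-1}\psi$, so that $\phi\in\Lambda^l_{n-1/2}$ for all $l$.
Then $\zeta\nabla_j\phi\in\Lambda^l_{n-3/2}$ and $L(\zeta\nabla_j\phi)\in\Lambda^l_{n-1/2}$.
Both weights lie in $(0,n)$, so Proposition~\ref{prop:Lee} gives $\zeta\nabla_j\phi\in\Lambda^l_{n-1/2}$.
It follows from \eqref{eq:L} that $I(D_0)\phi=O(x^{n+1/2})$.
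The only indicial root in $[n-1/2,n+1/2]$ is the root $n$ on $E_0$.
Integrating the ordinary differential equation, we get
\begin{equation*}
\phi=x^n\phi_n+O(x^{n+1/2}),\qquad D_0\phi=nx^n\phi_n+O(x^{n+1/2}),
\end{equation*}
where $\phi_n$ is a continuous section of $E_0$.

Put $\chi_\delta=1-\zeta(x/\delta)$ and $\varrho_\delta=n^{-1}(D_0^2+nD_0)\chi_\delta$.
The function $\varrho_\delta$ is uniformly bounded and supported in $[\delta/2,\delta]$, and $\int\varrho_\delta\,dx/x=1$.
For small $\delta$,
\begin{equation*}
L(\chi_\delta\phi)=\psi-n\varrho_\delta x^n\phi_n+O(x^{n+1/2}),
\end{equation*}
with the error supported in the same layer.
If $u$ is bounded and $Lu=0$, pairing with $u$ yields
\begin{equation}
\label{eq:Green}
\langle u,\psi\rangle_{L^2}=n\int_M\langle a_\delta,\phi_n\rangle\,dV_{h_0}+O(\delta^{1/2}),\qquad
a_\delta=\int\varrho_\delta\,u^\top\,\frac{dx}{x}.
\end{equation}
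If $u$ has boundary value zero, then $a_\delta\to0$ in $L^1$ and hence $u=0$.
This proves uniqueness.
In general, the $a_\delta$ are bounded, and they have a weak-$*$ limit $a\in L^\infty(M;E_0)$ along some sequence $\delta\to0$.
Applying \eqref{eq:Green} to both $u$ and $Pa$, we find that $u=Pa$.
\end{proof}

\section{Proof of main theorems}
\label{sec:proof}

For $g=g_0+u$, consider the Einstein operator in Bianchi gauge,
\begin{equation*}
\cE(u)=2\bigl(\Ric_g+ng+\delta_g^*B_{g_0}u\bigr).
\end{equation*}
We have $\cE(0)=0$ and $\cE'(0)=L$; see~\cite{Biquard}.
For small $u$, the equation $\cE(u)=0$ is a quasilinear elliptic system.
Hence solutions that are small in $\Lambda^2$ are smooth and satisfy
\begin{equation}
\label{eq:Schauder}
\norm{u}_{\Lambda^l}\le C_l\norm{u}_{\Lambda^2}.
\end{equation}

The difference $\cE(u)-Lu$ may contain terms such as $u^\top\cdot D_0u^\top$ and $u^\top\cdot u^\perp$.
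For $u\in\cX$, we can only say that they lie in $T^2_k$, which is not enough.
We remove them by multiplying the equation by a matrix.

\begin{lem}
\label{lem:nonlinear}
There is an invertible endomorphism $\Theta(u)$, depending pointwise on small $u$, with $\Theta(0)=1$ and the following property. The formula
\begin{equation*}
N(u)=\Theta(u)\cE(u)-Lu
\end{equation*}
defines a real-analytic map from a neighborhood of $0$ in $\cX$ to $\cY$, with $N(0)=0$ and $N'(0)=0$.
\end{lem}

\begin{proof}
Let $D^2u$ denote the collection of all $D_iD_{i'}u$.
By \eqref{eq:commutator}, each $D_ju$ is a linear combination of its members.
By Proposition~\ref{prop:collar}, we can thus write on the collar
\begin{equation*}
\cE(u)=\cF(u,D_0u,D^2u)+x\,\mathcal{R}(u,D_0u,D^2u).
\end{equation*}
Here $\cF$ at a point $y\in M$ is the expression for $\cE$ on the half-space with the hyperbolic metric $x^{-2}(dx^2+h_0(y))$.
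Both $\cF$ and $\mathcal{R}$ are rational in $u$ and polynomial in the other variables.
The coefficients of $\cF$ are smooth in $y$ and independent of $x$.
Those of $\mathcal{R}$ are bounded together with all their $D_i$-derivatives.

Let $a\in E_0$ be small, and regard it as a constant tensor on the half-space.
The metric $x^{-2}(dx^2+h_0(y)+a)$ is again hyperbolic.
The tensor $x^{-2}a$ is trace-free.
Its divergence is a multiple of $(\tr_{h_0}a)\,dx/x$, and so vanishes.
Hence the gauge term is zero as well, and
\begin{equation}
\label{eq:constant}
\cF(a,0,0)=0.
\end{equation}

We expand $\cF$ at fixed $u^\top$ in the remaining variables $v=(u^\perp,D_0u,D^2u)$.
By \eqref{eq:constant},
\begin{equation*}
\cF=K(u^\top)(D_0u^\top+u^\perp)+c_1(u^\top)(D_0u^\perp,D^2u)+q_1(u^\top,v)(v,v),
\end{equation*}
where $K(u^\top)$ is an endomorphism of $E$, the map $c_1(u^\top)$ is linear, and $q_1(u^\top,v)$ is bilinear.
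By \eqref{eq:L} and \eqref{eq:indicial}, $K(0)$ acts on $E_0$, $E_1$, $E_2$ as $n$, $n+1$, $2n$.
It is therefore invertible, and we define
\begin{equation*}
\Theta(u)=K(0)K(\zeta u^\top)^{-1}
\end{equation*}
on the collar, and $\Theta=1$ elsewhere.
For $x\le1/2$, the first term of $\Theta\cF$ is now $K(0)(D_0u^\top+u^\perp)$, and it cancels the same term of $Lu$.
Thus
\begin{equation*}
N(u)=c(u^\top)(D_0u^\perp,D^2u)+q(u^\top,v)(v,v)+x\,\mathcal{R}_1(u,D_0u,D^2u),
\end{equation*}
where $c(0)=0$ and $\mathcal{R}_1$ vanishes to second order at the origin.

Let $u\in\cX$ be small.
By \eqref{eq:products}, the second and third terms lie in $T^1_k$ near $M$.
The first is a sum of terms $c(u^\top)D_iF$, where $F$ is $u^\perp$ or some $D_{i'}u$, so that $\zeta F\in T^2_{k+1}$.
We write
\begin{equation*}
c(u^\top)D_iF=D_i\bigl(c(u^\top)F\bigr)-D_i\bigl(c(u^\top)\bigr)F.
\end{equation*}
We have $D_i(c(u^\top))=c'(u^\top)D_iu^\top+O(x)$, so the last term lies in $T^1_k$ near $M$.
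The preceding term is of the form allowed in $\cY$.
Away from $M$, it suffices to note that $N(u)\in\Lambda^k$.

Each of these expressions is a convergent power series in the Banach algebra $\Lambda^k$ or $\Lambda^{k+1}$, combined with the bounded products \eqref{eq:products}.
Each is of order at least two in $u$.
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measurable}]
By Proposition~\ref{prop:linear}, Lemma~\ref{lem:nonlinear} and the analytic implicit function theorem, the equation
\begin{equation}
\label{eq:fixed}
u=Pa-GN(u)
\end{equation}
has a unique solution in a fixed small ball of $\cX$ for each small $a$.
The solution is analytic in $a$, and $\norm{u}_\cX\le C\norm{a}_\infty$.
It has boundary value $a$ and satisfies $\Theta(u)\cE(u)=Lu+N(u)=0$.
Set $g=g[a]=g_0+u$.
This metric is complete and smooth, and \eqref{eq:Schauder} gives the estimates in (1).

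Put $\omega=B_{g_0}u$, and apply $B_g$ to the equation $\cE(u)=0$.
The contracted Bianchi identity and the formula $2B_g\delta_g^*=\nabla_g^*\nabla_g-\Ric_g$ give
\begin{equation*}
(\nabla_g^*\nabla_g-\Ric_g)\,\omega=0.
\end{equation*}
For small $a$, the metric $g$ has bounded curvature and $\Ric_g\le-g$.
Since $\omega$ is bounded, the Omori--Yau maximum principle applied to $\abs{\omega}_g^2$ shows that $\omega=0$.
Hence $\Ric_g=-ng$, and (1) is proved.

At almost every $y$, we have $u\to a(y)$ and, by \eqref{eq:zero}, $\abs{D_iu}_1\to0$ nontangentially.
The curvature of $g$ then tends to that of the hyperbolic metric $x^{-2}(dx^2+h_0(y)+a(y))$.
This proves (2).

For (3), fix $y_0\in U$.
Take a smooth section $a'$ of $E_0$ that equals $a$ near $y_0$, with $\abs{a'}\le\norm{a}_\infty$.
We look for smooth sections $u_1$, $u_2$ of $E$ such that
\begin{equation*}
\cE(a'+xu_1+x^2u_2)=O(x^{5/2}).
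\end{equation*}
By Proposition~\ref{prop:collar}, the left-hand side is a polynomial of degree two in $x$ up to an error of this size.
Its constant term vanishes by \eqref{eq:constant}.
For $s=1,2$, its coefficient of $x^s$ is $(I(s)+O(\abs{a'}))u_s$ plus terms determined by the earlier coefficients.
Since $0<s<n$, the endomorphism $I(s)$ is invertible, and we can solve for $u_1$ and $u_2$.

Put $\hat u=\zeta(x/\delta)(a'+xu_1+x^2u_2)$.
Then $\cE(\hat u)\in\Lambda^k_{5/2}$, and $\norm{\hat u}_\cX\le C\norm{a}_\infty+o(1)$ as $\delta\to0$.
We fix $\delta$ so small that $\norm{\hat u}_\cX\le C\varepsilon$.
The difference $w=u-\hat u$ satisfies
\begin{equation*}
(L+A)w=-\Theta(\hat u)\cE(\hat u),\qquad A=\int_0^1N'(\hat u+tw)\,dt.
\end{equation*}
Here $A$ is a differential operator of order two whose coefficients are $O(\varepsilon)$ in $\Lambda^k$.
By Lemma~\ref{lem:nonlinear}, its norm as a map $\cX\to\cY$ is also $O(\varepsilon)$.

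Taking $\varepsilon$ small, independently of $a$, we obtain two properties.
By Proposition~\ref{prop:Lee}, $L+A\colon\Lambda^{k+2}_s\to\Lambda^k_s$ is invertible for $s=1,2,5/2$.
By Proposition~\ref{prop:linear}, $L+A$ is injective on the elements of $\cX$ with boundary value zero.
Since $\Lambda^{k+2}_s$ consists of such elements, we conclude the following for these $s$: if $v\in\cX$ has boundary value zero and $(L+A)v\in\Lambda^k_s$, then $v\in\Lambda^{k+2}_s$.

Let $\eta\in C^\infty(\overline{X})$ be a cutoff function supported in a small neighborhood of $y_0$.
Then $\eta w\in\cX$ has boundary value zero.
The commutator $[L+A,\eta]$ has coefficients that are $O(x)$, so $(L+A)(\eta w)\in\Lambda^k_1$.
Hence $\eta w\in\Lambda^{k+2}_1$.
Repeating the argument twice with smaller supports, we get $\eta w\in\Lambda^{k+2}_2$ and then $\eta w\in\Lambda^{k+2}_{5/2}$.
Near $y_0$, the tensor $x^2g$ therefore differs from a smooth one by an error whose $D_i$-derivatives up to order two are $O(x^{5/2})$.
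It is thus of class $C^2$ up to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Put $a=nh/\tr_{h_0}h-h_0$.
This is a smooth section of $E_0$ with $\norm{a}_\infty\le C\sup\abs{h-h_0}$.
By Theorem~\ref{thm:measurable}, $g=g[a]$ is Poincar\'e--Einstein with conformal infinity $[h_0+a]=[h]$, and it satisfies the required estimate.
Its operator $\Delta_L+2n$ is a small perturbation of the isomorphism $L\colon H^2\to L^2$.
As any element of the $L^2$ kernel lies in $H^2$, the metric $g$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
(1) The tensor $u=g-g_0$ satisfies $\cE(u)=0$, and $\norm{u}_{\Lambda^{k+2}}\le C\varepsilon'$ by \eqref{eq:Schauder}.
We must show that $u$ is small in $\cX$.
For $0<\delta\le1$, put $u_\delta=(1-\zeta(x/\delta))u$.
Then $\Theta(u_\delta)\cE(u_\delta)$ is supported in the layer $\delta/2\le x\le\delta$, so its norm in $T^1_k$ is at most $C\varepsilon'$.
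Since $u_\delta$ has compact support, Proposition~\ref{prop:linear} gives
\begin{equation*}
u_\delta=GLu_\delta=G\bigl(\Theta(u_\delta)\cE(u_\delta)-N(u_\delta)\bigr).
\end{equation*}
Thus $\norm{u_\delta}_\cX\le C\varepsilon'+C\norm{u_\delta}_\cX^2$ as long as $u_\delta$ lies in a fixed small ball of $\cX$.
The norm $\norm{u_\delta}_\cX$ is continuous in $\delta$ and is $O(\varepsilon')$ for $\delta=1$.
If $\varepsilon'$ is small, it is therefore $O(\varepsilon')$ uniformly in $\delta$.
Letting $\delta\to0$, we get $\norm{u}_\cX\le C\varepsilon'$.

Now $u+GN(u)$ is a bounded solution of the homogeneous equation.
By Proposition~\ref{prop:linear}, it equals $Pa$ for some $a$, and $\norm{a}_\infty\le C\varepsilon'$ because $a$ is its boundary value.
So $u$ is the small solution of \eqref{eq:fixed}, that is, $g=g[a]$.
The datum $a$ is determined by $g$ as a boundary value.
This argument also applies to metrics of class $C^{2,1/2}$, which are then smooth by ellipticity.

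(2) Given $\varepsilon_1>0$, we first make $g$ lie within $\varepsilon_1$ of $g_0$ in $\Lambda^2$.
Small balls of $g$ have almost Euclidean volume, uniformly, since this is true for $g_0$.
By Anderson's bound for the harmonic radius~\cite[Section 3]{Anderson90} and the Einstein equation, $g$ has bounded geometry, with bounds independent of $g$.
For small $r>0$, let $\varphi_1(p)$ be the center of mass with respect to $g$ (see~\cite{Karcher}) of the measure
\begin{equation*}
\zeta\bigl(d_{g_0}(p,\cdot)^2/r^2\bigr)\,dV_{g_0}.
\end{equation*}
Let $\varphi_0$ be the map so defined when $g=g_0$.
In normal coordinates, the equation for $\varphi_0(p)$ depends smoothly on $(p,r)$ down to $r=0$, where the solution is $p$.
We may therefore fix $r$ so that $\norm{\varphi_0^*g_0-g_0}_{\Lambda^2}<\varepsilon_1/2$.

We claim that $\norm{\varphi_1^*g-g_0}_{\Lambda^2}<\varepsilon_1$ if $\varepsilon'$ is small enough.
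Otherwise there are Einstein metrics $g_\nu$ tending uniformly to $g_0$ and points $p_\nu$ near which this fails.
Along a subsequence, both $(X,g_0,p_\nu)$ and $(X,g_\nu,p_\nu)$ converge in the smooth pointed sense, and the identity maps converge locally uniformly to an isometry of the limits.
The function of $(p,p')$ whose minimum in $p'$ defines $\varphi_1(p)$ is an integral of $d_{g_\nu}(p',\cdot)^2$ against a weight smooth in $p$.
It converges smoothly to the same limit as the function defining $\varphi_0$.
Hence $\varphi_1^*g_\nu-\varphi_0^*g_0\to0$ smoothly near $p_\nu$, a contradiction.

The map $\varphi_1$ is a local diffeomorphism that moves points a bounded distance, and it pulls $g$ back to a complete metric.
It is thus a covering homotopic to the identity, hence a diffeomorphism.
We replace $g$ by $\varphi_1^*g$.

It remains to impose the gauge.
For a vector field $V$ small in $\Lambda^3$, let $\varphi_V(p)=\exp_pV(p)$, defined with $g_0$.
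The map
\begin{equation*}
(V,g)\longmapsto B_{\varphi_V^*g_0}\,g
\end{equation*}
is continuously differentiable from a neighborhood of $(0,g_0)$ in $\Lambda^3\times\Lambda^2$ to $\Lambda^1$.
Its derivative in $V$ at this point is $-B_{g_0}\mathcal{L}_Vg_0=-(\nabla_{g_0}^*\nabla_{g_0}+n)V^\flat$.
This is an isomorphism $\Lambda^3\to\Lambda^1$, by the maximum principle, exhaustion and Schauder's estimate.
So the map vanishes for a unique small $V$.
The metric $(\varphi_V)_*g$ then satisfies \eqref{eq:gauge} and is within $C\varepsilon_1$ of $g_0$ in $\Lambda^2$.
For small $\varepsilon_1$, part (1) applies to it.
The resulting map $\varphi$ is smooth, being an isometry between smooth metrics.
Both $\varphi_1$ and $\varphi_V$ are constructed canonically, so they commute with the common isometries.
\end{proof}

\section{Hyperbolic manifolds and explicit examples}
\label{sec:hyperbolic}

In this section, $g_0$ is the hyperbolic metric on the ball and $h_0$ is a round metric.
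All the constants above then depend only on $n$.

\begin{proof}[Proof of Corollary~\ref{cor:Kleinian}]
Take $\varepsilon_n<\min(\varepsilon,\varepsilon')$ so small that $\norm{g[a]-g_0}_{\Lambda^2}<\varepsilon'$ for $\norm{a}_\infty<\varepsilon_n$.
An isometry $\gamma$ of $g_0$ preserves the norm of $\Lambda^2$ and the condition \eqref{eq:gauge}.
By Theorem~\ref{thm:converse}(1), we have $\gamma^*g[a]=g[a']$ for some $a'$.
The map $\gamma$ is smooth on the closed ball and preserves nontangential convergence, so $[h_0+a']=\gamma^*[h_0+a]$.
If $[h_0+a]$ is $\Gamma$-invariant, then $a'=a$ for all $\gamma\in\Gamma$, which proves (1).

For (2), lift the metric to the ball and apply Theorem~\ref{thm:converse}(2).
Since $\varphi$ commutes with $\Gamma$, the metric $g[a]$ is $\Gamma$-invariant, and so is its boundary structure.

Under the assumption of (3), there is a conical limit point $y$ at which the conclusion of Theorem~\ref{thm:measurable}(2) holds.
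There are $\gamma_\nu\in\Gamma$ such that, for every $p$, the points $\gamma_\nu p$ tend to $y$ within a cone.
The sectional curvatures of $g[a]$ at $\gamma_\nu p$ tend to $-1$.
They are the same as those at $p$, which must therefore equal $-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Use stereographic coordinates $(t,y_1,\dots,y_{n-1})$ on $S^n$.
Let $\eta$ be a smooth function with compact support and $\abs{\eta}\le1$.
For small $\sigma>0$ and large $\lambda$, put
\begin{equation*}
h=dt^2+e^{2f}dy_1^2+e^{-2f}dy_2^2+\sum_{j\ge3}dy_j^2,\qquad f=\sigma\eta\sin(\lambda t).
\end{equation*}
This defines a smooth conformal class on $S^n$ whose $C^0$ distance from the round one is $O(\sigma)$, uniformly in $\lambda$.
By Theorem~\ref{thm:smooth}, we may fix $\sigma$ so that, for every $\lambda$, it bounds a Poincar\'e--Einstein metric with sectional curvatures within $1/N$ of $-1$.

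The volume form of $h$ is Euclidean.
The projection that forgets $y_1$ and $y_2$ is a Riemannian submersion onto a flat space, with minimal fibers and integrable horizontal distribution.
All derivatives of $f$ in the variables $y_j$ are bounded independently of $\lambda$.
Hence
\begin{equation*}
\Scal=-2(\partial_tf)^2+O(1),\qquad\Ric(\partial_{y_j},\partial_{y_j})=-2(\partial_{y_j}f)^2=O(1)\quad(j\ge3).
\end{equation*}
If $\eta\not\equiv0$, the integral of $\Scal$ tends to $-\infty$ as $\lambda\to\infty$.
Let $\chi$ be a fixed cutoff function equal to $1$ near the support of $\eta$.
Testing the Yamabe functional on $\chi$, we see that the Yamabe constant tends to $-\infty$.

Now let $n=6$, and take $\beta=\chi y_3\,dy_4$.
Near the support of $\eta$, we have $d\beta=dy_3\wedge dy_4$.
This form is coclosed there, because the volume density and the coefficients $h^{33}$, $h^{44}$ are constant.
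The Ricci term in \eqref{eq:Weyl} involves there only the two bounded components with $j=3,4$.
Outside the support of $\eta$, nothing depends on $\lambda$.
The second term of \eqref{eq:Weyl} is therefore
\begin{equation*}
-\frac{16}{5}\int(\partial_tf)^2\,dV_h+O(1),
\end{equation*}
which is negative for large $\lambda$.
Finally, let $\eta$ be a sum of $N$ such functions, chosen so that the corresponding functions $\chi$ have disjoint supports.
We obtain $N$ forms $\beta$ with disjoint supports, and the quadratic form in \eqref{eq:Weyl} is negative definite on their span.
\end{proof}

\end{document}
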